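# The real Łojasiewicz exponent exceeds $d^n$: error bounds, gradient inequalities and exact penalties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For complex polynomials of degree at most $d$ in $n$ variables, the worst Łojasiewicz exponent is $d^n$. In 1999 Kollár suggested that the same might hold over the reals. We show that it fails by an exponential factor in every degree $d\ge2$, even for equations with an isolated zero. In the other direction, we prove a global error bound with exponent $((2d-1)^n+1)/2$ for every real polynomial system, whatever the number of constraints. This follows from a new gradient inequality, whose exponent we show to be optimal up to a factor independent of $n$. As a consequence, every polynomial program with finite value has an explicit exact penalty function.

## 1. Introduction

Let $g_1,\dots,g_m$ be real polynomials in $n$ variables of degree at most $d$, where $d\ge 2$. Put
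$$S=\{x\in\mathbb R^n: g_1(x)\le0,\dots,g_m(x)\le 0\},\qquad \psi(x)=\max_i\,[g_i(x)]_+ ,$$
and assume $S\neq\emptyset$. An equation counts as two inequalities.

Consider minimizing $f$ over $S$, with $f_*=\inf_S f$ finite. A function $\Pi\ge0$ vanishing exactly on $S$ is an *exact penalty* if $\inf_{\mathbb R^n}(f+c\Pi)=f_*$ for all large $c$. This is equivalent to
$$[f_*-f]_+\le C\,\Pi\quad\text{on }\mathbb R^n\text{ for some } C,$$
and then the two problems also have the same minimizers for large $c$ [JPT, Theorem 3.1].

On compact sets some power of $\psi$ is exact [W, De, LPR]. Jiao, Phạm and Tuyen [JPT] characterized when $\psi^\alpha+\psi^\beta$ is exact on unbounded sets for some $\alpha,\beta$. These theorems do not say which powers work. That question is governed by two numbers.

* $L(n,d)$ is the infimum of the $N$ such that every system as above satisfies $\operatorname{dist}(x,S)^N\le C\psi(x)$ on each compact set.
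* $G(n,d)$ is the infimum of the $N>1$ such that every real polynomial $f$ of degree at most $d$ in $n$ variables with $f(0)=0$ satisfies $|f|^{1-1/N}\le C|\nabla f|$ near $0$.

Throughout, constants $C,c>0$ may depend on the polynomials and on the compact set.

### Previous results

The equations
$$x_2=x_1^d,\quad\dots,\quad x_n=x_{n-1}^d,\quad x_n^d=0 \tag{1}$$
show that $L(n,d)\ge d^n$. To my knowledge no better lower bound was known; compare [K99, BM]. Over $\mathbb C$, the value $d^n$ is optimal [K88, JKS, CKT].

At an isolated point of $S$, Kollár [K99] proved the upper bound $\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n$. In Remark 5 of that paper he raised the possibility that it can be replaced by $d^n$.

Without isolatedness, the following upper bounds were known.

| Systems | Exponent | Source |
|---|---|---|
| equations only | $d(6d-3)^{n-1}$ | Kurdyka–Spodzieja [KS] |
| $r$ inequalities, $s$ equations | $\min\{(d+1)(3d)^{n+r+s-1},\ d(6d-3)^{n+r-1}\}$ | Li–Mordukhovich–Phạm [LMP] |
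| any number of constraints | $d^{O(n^2)}$ | Basu–Mohammad-Nezhad [BM] |
| convex inequalities | $((2d-1)^n+1)/2$ | Borwein–Li–Yao [BLY] |

For the gradient inequality, D'Acunto and Kurdyka [DK] proved $G(n,d)\le d(3d-3)^{n-1}$. The smaller value $(d-1)^n+1$ was known when $f$ has an isolated zero [G], and when $n=2$ [NPH]; see also [HN]. The sum of squares of the equations (1), taken in degree $d/2$, gives $G(n,d)\ge2(d/2)^n$ for even $d$.

### New results

The first theorem answers Kollár's question in the negative.

**Theorem A.** *There is an absolute constant $C_0$ with the following property. For all $n,d\ge2$ there are polynomials $h_1,\dots,h_k$ in $n$ variables, with integer coefficients and degree at most $d$, such that:*

* *the origin is an isolated common real zero of the $h_i$;*
* *along some real curve tending to the origin, one coordinate $t$ is positive and $\max_i|h_i|\le Ct^E$, where*
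$$E\ \ge\ \Big(3-\frac3d\Big)^{n/9}\exp\big(-C_0\sqrt n\log n\big)\; d^{\,n}.$$

*In particular, there is an absolute constant $n_0$ such that*
$$L(n,d)\ge(1.04\,d)^n\qquad\text{for all } n\ge n_0\text{ and all } d\ge2 .$$
*Moreover, one can take $E>d^n$ when $n\ge19$ and $d\ge900$, and when $d=2$ and $n\ge3751$.*

The second theorem determines $G(n,d)$ within a factor $d+2$.

**Theorem B.** *For all $n\ge1$ and $d\ge2$,*
$$G(n,d)\le(d-1)^n+1 .$$
*The gradient inequality holds with this value of $N$ for real and complex polynomials, with no assumption on the critical set. For $n,d\ge3$,*
$$G(n,d)\ge(d-2)(d-1)^{n-2}.$$
*Hence $\lim_{n\to\infty}G(n,d)^{1/n}=d-1$.*

From now on, put
$$N_*=\frac{(2d-1)^n+1}{2}.$$

**Theorem C.** *Every system as above satisfies*
$$\operatorname{dist}(x,S)\le C\,(1+|x|)^2\,\psi(x)^{1/N_*}\qquad\text{for all }x\in\mathbb R^n .$$
*In particular, $L(n,d)\le N_*$.*

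**Theorem D.** *Let $f$ be a polynomial of degree $q\ge1$ with $f_*$ finite.*

**(a)** *The penalty $(1+|x|)^{q+1}\psi^{1/N_*}$ is exact.*

**(b)** *Suppose that $q\le d$ and that, for all sequences $(x_k)$ in $\mathbb R^n$,*
$$\psi(x_k)\to0\ \Rightarrow\ [f_*-f(x_k)]_+\to0,\qquad f(x_k)\to-\infty\ \Rightarrow\ \psi(x_k)\to\infty. \tag{2}$$
*Then $\psi^{1/N_*}+\psi^{4N_*-2}$ is exact. If $f$ is also bounded below, then $\psi^{1/N_*}$ is exact.*

**(c)** *For $n\ge n_0$, both (a) and (b) become false if $1/N_*$ is replaced by any number larger than $(1.04\,d)^{-n}$. This happens even for linear $f$ and compact $S$.*

By [JPT, Theorem 5.3], condition (2) is necessary and sufficient for some $\psi^\alpha+\psi^\beta$ to be exact. So (b) says that if any exponents work, then these explicit ones do.

I do not determine the exact exponential growth rate of $L(n,d)$. Theorems A and C place it between $(3-3/d)^{1/9}d$ and $2d-1$.

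## 2. Proof of Theorem A

Over $\mathbb R$, one equation can enforce many: if $0<\Psi_i\le1$ for all $i$, then $\prod\Psi_i=1$ forces every $\Psi_i=1$. We choose $\Psi_i$ to be a quotient of products of polynomials of degree below $d$, in such a way that $\Psi_i=1$ is a relation of order about $3d$.

The product $\prod\Psi_i$ has far too high a degree. We therefore insert its factors, one at a time, as coefficients in a chain like (1). Each step of the chain still multiplies the exponent by about $d$, and the product can be read off from the chain variables at small cost.

We write $X\asymp Y$ if $X/Y$ stays between two positive constants.

### 2.1. An identity

In two variables $A,B$, put
$$\sigma_1=3B-8A,\qquad \sigma_2=6B+5A,\qquad \sigma_3=3A-2B .$$
Direct expansion gives
$$\sigma_1+\sigma_2+\sigma_3=7B,\qquad \sigma_1\sigma_2+\sigma_1\sigma_3+\sigma_2\sigma_3=-49A^2 .$$
With $H=7B+\sigma_1\sigma_2\sigma_3$, it follows that
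$$\prod_{k=1}^3(1\pm\sigma_k)=1-49A^2\pm H .$$

Let $\lambda_1,\dots,\lambda_6$ be the six functions $1\pm\sigma_k$, and let $\lambda_7,\lambda_8$ be $1\pm7A$. Then
$$\Psi(A,B):=\frac{\lambda_1\cdots\lambda_6}{(\lambda_7\lambda_8)^2}=1-\Big(\frac{H}{1-49A^2}\Big)^2. \tag{3}$$

We have $H(A,0)=-120A^3$ and $\partial_BH(0,0)=7$. By the implicit function theorem there is an analytic function $\varphi(A)=\frac{120}7A^3+O(A^4)$ such that, near the origin,
$$0<\Psi\le1,\qquad \Psi(A,B)=1\iff B=\varphi(A),\qquad \Psi(A,0)=1-O(A^6). \tag{4}$$

### 2.2. The chain

Fix $r\ge1$, and put $M=8r$ and $d_0=2\lfloor d/2\rfloor$. Choose positive integers $p,e,d_1,\dots,d_M$ such that
$$e\text{ is odd},\qquad p+e\le d,\qquad d_j\le d,\qquad \Delta:=d_1\cdots d_M\ge e .$$

We use the $9r+1$ variables $t,x_1,\dots,x_M,u_1,\dots,u_r$, and the abbreviations
$$u_{r+1}=0,\qquad x_{M+1}=u_1^e .$$
For $1\le i\le r$ and $1\le k\le8$, put
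$$\Psi_i=\Psi(u_i^p,u_{i+1}),\qquad \ell_{(k-1)r+i}=\lambda_k(u_i^p,u_{i+1}).$$
Each $\ell_j$ has degree at most $p$ and constant term $1$. Hence the equations
$$x_1=t^{d_0}+u_1^2+\dots+u_r^2,\qquad \ell_j\,x_{j+1}=x_j^{d_j}\quad(1\le j\le M) \tag{5}$$
have degree at most $d$.

Let $W$ be the set of nonzero real solutions of (5) in a small neighborhood of the origin, chosen so that all $\ell_j$ are positive and (4) applies. Since $d_0$ is even, every solution has $x_1\ge0$. If $x_1=0$, then $t=0$ and $u=0$, and so all $x_j$ vanish. Therefore, on $W$,
$$x_1,\dots,x_{M+1}>0,\qquad u_1>0,\qquad \ell_j=x_j^{d_j}/x_{j+1}. \tag{6}$$

**Lemma 1.** *Let $P,Q$ be nonconstant monomials in $x_1,\dots,x_M,u_1$. Suppose there are constants $w_i>0$ with*
$$P/Q=\Psi_1^{w_1}\cdots\Psi_r^{w_r}\quad\text{on }W .$$
*Then the origin is an isolated real solution of (5) together with $P=Q$. Moreover, there is a curve in $W$ tending to the origin on which $t>0$ and*
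$$|P-Q|\le Ct^E,\qquad E=\frac{2(3p)^r\,d_0\,\Delta}{e}.$$

*Proof.* Suppose $P=Q$ at a point of $W$. By (4), every $\Psi_i$ equals $1$, so $u_{i+1}=\varphi(u_i^p)$ for $1\le i\le r$. The function $\varphi$ is positive at small positive arguments, and $u_1>0$. By induction $u_{r+1}>0$, which contradicts $u_{r+1}=0$. So the origin is isolated.

For small $s>0$, set $u_1=s$ and $u_{i+1}=\varphi(u_i^p)$ for $1\le i<r$. Then $u_i\asymp s^{(3p)^{i-1}}$. Define successively
$$x_j=(\ell_jx_{j+1})^{1/d_j},\qquad j=M,M-1,\dots,1 .$$
Then $x_1\asymp s^{e/\Delta}$. Since $e\le\Delta$, we have $\sum u_i^2=O(s^2)=o(x_1)$, so we may put
$$t=\Big(x_1-\sum u_i^2\Big)^{1/d_0}\asymp s^{e/(d_0\Delta)} .$$

This is a curve in $W$ tending to the origin. On it, $\Psi_i=1$ for $i<r$, while
$$1-\Psi_r=O(u_r^{6p})=O\big(s^{2(3p)^r}\big)=O(t^E).$$
Hence $P-Q=Q\,(\Psi_r^{w_r}-1)=O(t^E)$. ∎

It remains to express $P=Q$ by equations of degree at most $d$. We do this in two ways.

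### 2.3. Any degree, with few extra variables

Take $r=ab$ with $a,b\ge1$. Take $e=1$, $p=d-1$, and $d_j=d$ for $1\le j\le M$. Put $D=d^a$, and write $y_\nu=x_{\nu a+1}$ for $0\le\nu\le8b$. By (6), the following product telescopes on $W$:
$$\prod_{h=1}^a\ell_{(\nu-1)a+h}^{\,d^{a-h}}=\frac{y_{\nu-1}^D}{y_\nu}\qquad(1\le\nu\le 8b). \tag{7}$$

Because $a$ divides $r$, the exponent with which $\ell_{(k-1)r+i}$ occurs in (7) depends only on $i$. Call it $w_i$. The indices $\nu\le6b$ account for the factors with $k\le6$, and the other indices for $k=7,8$. Put
$$Y_1=y_0\cdots y_{6b-1},\quad Y_2=y_1\cdots y_{6b},\quad Y_3=y_{6b}\cdots y_{8b-1},\quad Y_4=y_{6b+1}\cdots y_{8b}.$$
Then (3) and (7) give
$$\prod_i\Psi_i^{w_i}=\frac{Y_1^D/Y_2}{(Y_3^D/Y_4)^2}=\frac PQ,\qquad\text{where } P=Y_1^DY_4^2,\quad Q=Y_2Y_3^{2D}.$$

We compute these monomials with auxiliary variables, each defined by an equation $z=z'z''$ or $z=(z')^d$ in earlier variables. This takes:

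* $16b-4$ variables for $Y_1,\dots,Y_4$;
* $2a$ more for $Y_1^D$ and $Y_3^D$;
* two more for $Y_4^2$ and $Y_3^{2D}$.

The equation $P=Q$ is now quadratic. The auxiliary variables are nonconstant monomials in the original ones. So the origin remains an isolated solution, and the curve of Lemma 1 lifts to a curve that tends to the origin and satisfies all auxiliary equations exactly.

Since $2d_0\ge d$, Lemma 1 gives $E\ge(3-3/d)^{r}d^{9r+1}$. We have thus obtained a system in $n_1$ variables with
$$n_1=9ab+16b+2a-1,\qquad \frac E{d^{\,n_1}}\ \ge\ \Big(3-\frac3d\Big)^{ab}d^{-16b-2a+2}. \tag{8}$$
The gain is exponential in $ab$, while the loss is exponential only in $a+b$.

### 2.4. Large degree, with no extra variables

Take $e=6r+1$, assume $d\ge2e$, and put $p=d-e$. Let
$$\kappa_0=0,\qquad \kappa_j=1\ \ (1\le j\le6r),\qquad \kappa_j=-2\ \ (6r<j\le M).$$
Since $e$ is odd, $\kappa_j$ is invertible modulo $e$ for $j\ge1$. We can therefore choose $d_j\in(d-e,d]$ so that
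$$c_j=\frac{\kappa_jd_j-\kappa_{j-1}}e$$
is an integer. Each $d_j$ exceeds $e$, so $\Delta\ge e$. By (3) and (6), on $W$,
$$\prod_i\Psi_i=\prod_{j=1}^M\ell_j^{\kappa_j}=x_{M+1}^2\prod_{j=1}^Mx_j^{\kappa_jd_j-\kappa_{j-1}}=\Big(\frac PQ\Big)^e,$$
where
$$P=u_1^2\prod_{j=1}^{6r}x_j^{c_j},\qquad Q=\prod_{j=6r+1}^{M}x_j^{-c_j}.$$

For $j\le6r$ we have $0<c_j\le d/e$. For $j>6r$ we have $0<-c_j\le(2d+1)/e$. Consequently
$$\deg P\le2+\frac{6rd}e=2+d-\frac de\le d,\qquad \deg Q\le\frac{2r(2d+1)}e\le d .$$

Lemma 1 applies with $w_i=1/e$. It gives a system in $n_2$ variables with
$$n_2=9r+1,\qquad \frac E{d^{\,n_2}}\ \ge\ \frac{2\cdot3^r}{6r+1}\Big(1-\frac{6r+1}d\Big)^{9r+1}. \tag{9}$$

### 2.5. Choice of parameters

Adding a variable $t'$ and the equation $t=(t')^d$ keeps the origin isolated and multiplies $E$ by $d$. (Compare Pemantle's observation in [K99, Remark 5].) So we can increase the number of variables without changing the ratio $E/d^n$.

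For bounded $n$, example (1) gives the required estimate once $C_0$ is large enough. Now let $n$ be large.

*If $d\le n^2$*, use (8) with $a=b=\lfloor\sqrt n/3\rfloor-1$. Then $n_1<9(a+1)^2\le n$ and $a^2\ge n/9-4\sqrt n/3$. Hence
$$E/d^n\ \ge\ (3-3/d)^{n/9}\;3^{-4\sqrt n/3}\;n^{-12\sqrt n}.$$

*If $d>n^2$*, use (9) with $r=\lfloor(n-1)/9\rfloor$. Then $e\le n$ and $d\ge2e$. Hence
$$E/d^n\ \ge\ \frac{2\cdot3^r}n\Big(1-\frac1n\Big)^n\ \ge\ \frac{3^{n/9}}{6n}.$$

This proves the main estimate. Near the origin, the distance from a point of the curve to the zero set equals its norm, which is at least $t$. So $L(n,d)\ge E$. Since $(3/2)^{1/9}>1.04$, we get $E\ge(1.04\,d)^n$ for all $n$ beyond an absolute constant $n_0$.

For the explicit cases, take $r=2$ in (9). Then $n_2=19$, and for $d\ge900$,
$$E/d^{19}\ge\tfrac{18}{13}\,(1-247/d)>1 .$$
Next take $d=2$, $a=56$, $b=7$ in (8). Then $n_1=3751$. Since $(3/2)^7>2^4$,
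$$E/2^{n_1}\ge(3/2)^{392}\,2^{-222}>1 .$$
Adding variables covers all larger $n$. Theorem A is proved. ∎

**Remark.** Kollár's question also concerns the exponent at infinity, and the answer there is negative too. Denote the variables of Theorem A by $z$, and choose $\rho>0$ so that the origin is the only zero with $|z|\le\rho$. With one new variable $v$, put
$$\Phi(z,v)=\max\big\{\pm h_i(z),\ |z|^2-\rho^2,\ \pm(tv^{d-1}-1)\big\}.$$
Then $\Phi>0$ everywhere. Along the curve, with $v=t^{-1/(d-1)}$, we have $\Phi\le C|(z,v)|^{-(d-1)E}$. For large $n$, the number $(d-1)E$ exceeds $d^{n+1}$.

## 3. Proof of Theorem B

Put $\delta=d-1$.

### 3.1. The upper bound

We measure the exponent on a normalized blow-up, as in Lejeune-Jalabert–Teissier [LT]. The bound on multiplicities in Step 1 is the one Ein and Lazarsfeld [EL] used for the effective Nullstellensatz; we include its proof.

Let $f\in\mathbb C[z_1,\dots,z_n]$ be nonconstant, of degree at most $d$, with $f(0)=0$. Put $\mu=\delta^n$. We must show that
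$$|f|^\mu\le C|\nabla f|^{\mu+1}\quad\text{near }0\in\mathbb C^n. \tag{10}$$
The real case follows by restriction.

Homogenize the partial derivatives of $f$ to forms $F_1,\dots,F_n$ of degree $\delta$. They generate a nonzero ideal sheaf $J$ on $\mathbb P^n$. The blow-up of $J$ is the closure of the graph of $(F_1:\dots:F_n)$ in $\mathbb P^n\times\mathbb P^{n-1}$. Let $X$ be its normalization, with projections
$$\pi:X\to\mathbb P^n,\qquad \pi':X\to\mathbb P^{n-1}.$$
Then $J\mathcal O_X=\mathcal O_X(-Z)$ for an effective Cartier divisor $Z$. Write $Z=\sum r_iZ_i$ with distinct prime divisors $Z_i$ and $r_i\ge1$.

**Step 1: $r_i\le\mu$ for every $i$.** Consider the divisor classes $\mathcal A=\pi^*\mathcal O(\delta)$ and $\mathcal B=\pi'^*\mathcal O(1)$. Both are globally generated, and $\mathcal A-\mathcal B=Z$. Since $\mathcal A^n=\mu$ and $\mathcal B^n\ge0$,
$$\mu\ \ge\ \mathcal A^n-\mathcal B^n=\sum_ir_i\sum_{k=0}^{n-1}\big(\mathcal A^k\,\mathcal B^{n-1-k}\cdot Z_i\big).$$
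All the intersection numbers on the right are nonnegative integers.

The map $X\to\mathbb P^n\times\mathbb P^{n-1}$ is finite, so $\mathcal A+\mathcal B$ is ample. Thus $(\mathcal A+\mathcal B)^{n-1}\cdot Z_i>0$, and each inner sum is at least $1$. This gives $\sum r_i\le\mu$.

**Step 2: if $0\in\pi(Z_i)$, then $\tilde f=f\circ\pi$ vanishes along $Z_i$ to order at least $r_i+1$.** We work on $\pi^{-1}(\mathbb C^n)$, where $\tilde f$ is regular. Since $X$ is normal, both $X$ and $Z_i$ are smooth at a general point of $Z_i$. Choose analytic coordinates $y_1,\dots,y_n$ there with $Z_i=\{y_1=0\}$.

Each $(\partial_jf)\circ\pi$ is divisible by $y_1^{r_i}$. By the chain rule, so is each $\partial\tilde f/\partial y_k$. In particular, $\tilde f$ is constant on the irreducible variety $Z_i\cap\pi^{-1}(\mathbb C^n)$. This variety contains a point over $0$, so the constant is $f(0)=0$. Integrating $\partial\tilde f/\partial y_1$ in $y_1$ now shows that $y_1^{r_i+1}$ divides $\tilde f$.

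**Step 3: conclusion.** If $0\in\pi(Z_i)$, then Steps 1 and 2 give
$$\operatorname{ord}_{Z_i}\tilde f^{\,\mu}\ \ge\ \mu(r_i+1)\ \ge\ (\mu+1)r_i. \tag{11}$$

Let $U\subset\mathbb C^n$ be the complement of those $\pi(Z_i)$ that do not contain $0$. It is a neighborhood of $0$. Near any point of $\pi^{-1}(U)$, one of the functions $\eta=(\partial_jf)\circ\pi$ is a local equation of $Z$. By (11), the quotient $\tilde f^{\,\mu}/\eta^{\mu+1}$ has no pole along any divisor there. By normality it is regular, hence locally bounded.

So $|\tilde f|^\mu\le C|(\nabla f)\circ\pi|^{\mu+1}$ locally on $\pi^{-1}(U)$. Since $\pi$ is proper and surjective, (10) follows. ∎

### 3.2. The lower bound

Let $n,d\ge3$ and $k=n-2$. Use variables $x_1,\dots,x_k,y,z$, and write $x_{k+1}=1$. Assign the weights
$$w(x_j)=\frac{1-(-\delta)^{j-k-1}}d\qquad(1\le j\le k+1).$$
Then $w(x_{k+1})=0$. For $j\le k$ we have $0<w(x_j)<1$ and $\delta\,w(x_j)+w(x_{j+1})=1$. Also,
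$$|w(x_1)-w(x_2)|=\delta^{-k}.$$

Write $\{x_1,x_2\}=\{\xi,\xi'\}$ with $w(\xi)>w(\xi')$, and put
$$w(z)=1-w(\xi),\qquad w(y)=\omega:=\frac1{(d-2)\,\delta^{k}} .$$
The $n$ monomials
$$x_j^{\delta}x_{j+1}\ \ (1\le j\le k),\qquad z\,\xi,\qquad z\,\xi'\,y^{d-2}$$
have degree at most $d$ and weight $1$.

Their exponent vectors are linearly independent: look successively at the exponents of $y,z,x_1,\dots,x_k$. The gradient of a monomial at $\mathbf 1=(1,\dots,1)$ is its exponent vector. Hence some real linear combination $f$ of these monomials has $\nabla f(\mathbf 1)$ equal to the unit vector in the $y$ direction. Euler's identity then gives $f(\mathbf 1)=\omega$.

Now set each variable $v$ equal to $\tau^{w(v)}$ and let $\tau\downarrow0$. This curve tends to the origin. By weighted homogeneity,
$$f=\omega\tau,\qquad|\nabla f|=\tau^{1-\omega}$$
along it. So $|f|^{1-1/N}\le C|\nabla f|$ forces $N\ge1/\omega=(d-2)(d-1)^{n-2}$. ∎

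## 4. Proof of Theorem C

The passage from a gradient inequality to an error bound is standard; see [KS, LMP]. To avoid any dependence on the number of constraints, we apply Theorem B to each polynomial piece of
$$F=\sum_{i=1}^m[g_i]_+^2 ,$$
without adding variables. This function is $C^1$, and $\psi^2\le F\le m\psi^2$.

**The bound on compact sets.** Fix $\bar x\in S$. For any $x$, let $I=\{i:g_i(x)>0\}$ and $F_I=\sum_{i\in I}g_i^2$. Then $F$ and $F_I$ have the same value and gradient at $x$. If $x$ is near $\bar x$, every $i\in I$ has $g_i(\bar x)=0$, so $F_I(\bar x)=0$.

There are finitely many sets $I$, and $\deg F_I\le2d$. Theorem B therefore gives a neighborhood $V$ of $\bar x$ on which
$$|\nabla F|\ge cF^{1-1/(2N_*)} .$$
Thus $h=F^{1/(2N_*)}$ satisfies $|\nabla h|\ge2\kappa$ on $V\setminus S$, for some $\kappa>0$.

Given $x$, let $y$ minimize the coercive function $h(y)+\kappa|y-x|$. Then $\kappa|y-x|\le h(x)$, so $y\in V$ when $x$ is close to $\bar x$. If $y\notin S$, minimality gives $|\nabla h(y)|\le\kappa$, which is impossible. Hence $y\in S$, and
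$$\operatorname{dist}(x,S)\le h(x)/\kappa\le C\psi(x)^{1/N_*}. \tag{12}$$
Near a point outside $S$, the function $\psi$ is bounded away from zero. So (12) holds on every compact set.

**The global bound.** Since $S\ne\emptyset$, we always have $\operatorname{dist}(x,S)\le C(1+|x|)$. By (12), it remains to treat points with $\max_j|x_j|\ge1$. After permuting coordinates and changing a sign, we may assume $x_n=\max_j|x_j|\ge1$.

The map
$$T(x)=(x_1/x_n,\dots,x_{n-1}/x_n,\,1/x_n)$$
is an involution of the half-space $\{x_n>0\}$. The point $y=T(x)$ lies in the box $[-1,1]^{n-1}\times[0,1]$. Consider the polynomial system
$$y_n^d\,g_i(T(y))\le0\quad(1\le i\le m),\qquad -y_n\le0 .$$
It has degree at most $d$ in $n$ variables. Let $\tilde S$ be its solution set and $\tilde\psi$ its residual. Then $\tilde\psi(y)=x_n^{-d}\psi(x)\le\psi(x)$.

If $\tilde S=\emptyset$, then $\tilde\psi\ge c$ on the box. So $\psi(x)\ge c$, and the claim is immediate. Otherwise, (12) applied to the new system gives
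$$\rho:=\operatorname{dist}(y,\tilde S)\le C\psi(x)^{1/N_*}.$$

It now suffices to prove $\operatorname{dist}(x,S)\le Cx_n^2\rho$. If $\rho\ge y_n/2$, this follows from $\operatorname{dist}(x,S)\le Cx_n$. If $\rho<y_n/2$, a point $y'\in\tilde S$ nearest to $y$ has $y_n'>y_n/2$. Then $T(y')\in S$, and
$$|T(y')-x|\le C\rho/y_n^2=Cx_n^2\rho .$$
This proves Theorem C. ∎

## 5. Proof of Theorem D

**Part (a).** Let $x'$ be a point of $S$ nearest to $x$. Then $|x'|\le C(1+|x|)$, so
$$f_*-f(x)\le f(x')-f(x)\le C(1+|x|)^{q-1}\operatorname{dist}(x,S).$$
Now apply Theorem C.

**Part (c).** Take the system of Theorem A and add the constraint of a small ball, so that $S=\{0\}$. Let $f=-t$. The residual $\psi$ is continuous and coercive, so (2) holds. Along the curve, $f_*-f=t$ and $\psi\le Ct^E$. Thus the penalties in (a) and (b) are not exact if $1/N_*$ is replaced by a number larger than $1/E$.

For part (b) we need a bound on value functions that does not assume the infimum is attained. Put $D=(2d-1)^n=2N_*-1$.

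**Lemma 2.** *Let $q_1,\dots,q_k$ be real polynomials in $(x,s)\in\mathbb R^n\times\mathbb R$ of degree at most $d$ in $x$. Let each $a_i(s)$ be $1$ or $s$. For $s>0$ put*
$$v(s)=\inf_{x\in\mathbb R^n}\sum_ia_i(s)\,[q_i(x,s)]_+^2 .$$
*As $s\to+\infty$, the following hold.*

1. *If $v(s)\to v_\infty\in\mathbb R$, then $|v(s)-v_\infty|=O(s^{-1/D})$.*
2. *If $v(s)\to\infty$, then $v(s)\ge cs^{1/D}$ for large $s$.*

*Proof.* For $I\subset\{1,\dots,k\}$, regard
$$P_I=\sum_{i\in I}a_iq_i^2+\varepsilon\sum_jx_j^{2d}$$
as a polynomial in $x$ over the field $K=\mathbb R(s,\varepsilon)$.

Consider the homogeneous parts of degree $2d-1$ of its $n$ partial derivatives. Their resultant is nonzero: as a polynomial in $\varepsilon$, its leading coefficient is the resultant of the forms $2d\,x_j^{2d-1}$. By Bézout's theorem, $K[x]/(\nabla_xP_I)$ has dimension $D$. Hence $1,P_I,\dots,P_I^D$ are linearly dependent in this quotient.

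Clearing denominators gives a nonzero real polynomial $R_I(v,s,\varepsilon)$, of degree at most $D$ in $v$, that vanishes whenever $v$ is a critical value of $P_I(\cdot,s,\varepsilon)$. Dividing by a power of $\varepsilon$ preserves this property for $\varepsilon\ne0$, and lets us assume $R_I(v,s,0)\not\equiv0$.

For $s,\varepsilon>0$, the coercive $C^1$ function
$$\sum_i a_i[q_i]_+^2+\varepsilon\sum_j x_j^{2d}$$
attains its minimum $v_\varepsilon(s)$. This minimum is a critical value of $P_I$, where $I$ is the set of indices with $q_i>0$ at a minimizer. Also $v_\varepsilon(s)\to v(s)$ as $\varepsilon\downarrow0$. There are finitely many sets $I$, so for every $s>0$ some $I$ satisfies
$$R_I(v(s),s,0)=0 .$$

By the Newton–Puiseux theorem, for each large $s$ the number $v(s)$ is therefore the value of one of finitely many convergent Puiseux series in $1/s$, whose exponents have denominators at most $D$. A series of this kind that tends to $v_\infty$ does so at rate $O(s^{-1/D})$. An unbounded one has modulus at least $cs^{1/D}$. In each case of the lemma, series with any other limiting behavior cannot equal $v(s)$ for large $s$. ∎

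**Part (b).** Write $\gamma=[f_*-f]_+$, and keep $F=\sum[g_i]_+^2$.

First let
$$v(s)=\inf_x\big([f-f_*+1]_+^2+sF\big).$$
A minimizing sequence in $S$ shows that $v(s)\le1$. The first condition in (2) shows that $v(s)\to1$: otherwise there would be points with $F\to0$ and $\gamma$ bounded away from zero.

By Lemma 2, at every point with $\gamma>0$ and for all $s$ beyond a fixed threshold,
$$\min(\gamma,1)\le1-[1-\gamma]_+^2\le sF+Cs^{-1/D}.$$
At such a point $F>0$. If $F$ is small, we may choose $s=F^{-D/(D+1)}$. The right side is then at most $CF^{1/(D+1)}\le C\psi^{1/N_*}$. Hence there is $\varepsilon_0>0$ such that
$$\gamma\le C\psi^{1/N_*}\qquad\text{wherever }\psi\le\varepsilon_0. \tag{13}$$

Next let
$$v(s)=\inf_x\big(F+[f-f_*+s]_+^2\big).$$
The second condition in (2) shows that $v(s)\to\infty$: otherwise there would be points with $F$ bounded and $f\to-\infty$. By Lemma 2, there is $s_0>0$ with $v(s)\ge cs^{1/D}$ for $s\ge s_0$. If $\gamma(x)\ge s_0$, taking $s=\gamma(x)$ gives $F(x)\ge c\,\gamma(x)^{1/D}$. Thus
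$$\gamma\le C\psi^{2D}\qquad\text{wherever }\gamma\ge s_0. \tag{14}$$

At all remaining points, $\gamma<s_0$ and $\psi>\varepsilon_0$, so again $\gamma\le C\psi^{1/N_*}$. Since $2D=4N_*-2$, we conclude that
$$\gamma\le C\big(\psi^{1/N_*}+\psi^{4N_*-2}\big)\quad\text{on }\mathbb R^n .$$
If $f$ is bounded below, then $\gamma$ is bounded, and (13) alone gives $\gamma\le C\psi^{1/N_*}$ everywhere. ∎

## References

[BM] S. Basu, A. Mohammad-Nezhad, *Improved effective Łojasiewicz inequality and applications*, Forum Math. Sigma 12 (2024); arXiv:2211.10034.

[BLY] J. M. Borwein, G. Li, L. Yao, *Analysis of the convergence rate for the cyclic projection algorithm applied to basic semialgebraic convex sets*, SIAM J. Optim. 24 (2014).

[CKT] E. Cygan, T. Krasiński, P. Tworzewski, *Separation of algebraic sets and the Łojasiewicz exponent of polynomial mappings*, Invent. Math. 136 (1999).

[DK] D. D'Acunto, K. Kurdyka, *Explicit bounds for the Łojasiewicz exponent in the gradient inequality for polynomials*, Ann. Polon. Math. 87 (2005).

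[De] J.-P. Dedieu, *Penalty functions in subanalytic optimization*, Optimization 26 (1992).

[EL] L. Ein, R. Lazarsfeld, *A geometric effective Nullstellensatz*, Invent. Math. 137 (1999).

[G] J. Gwoździewicz, *The Łojasiewicz exponent of an analytic function at an isolated zero*, Comment. Math. Helv. 74 (1999).

[HN] P.-D. Hoang, H.-D. Nguyen, *On the separation Łojasiewicz exponents of real analytic sets in the real plane*, arXiv:2603.15532.

[JKS] S. Ji, J. Kollár, B. Shiffman, *A global Łojasiewicz inequality for algebraic varieties*, Trans. Amer. Math. Soc. 329 (1992).

[JPT] L. Jiao, T.-S. Phạm, N. V. Tuyen, *Exact penalty functions in optimization with unbounded constraint sets*, arXiv:2507.03424.

[K88] J. Kollár, *Sharp effective Nullstellensatz*, J. Amer. Math. Soc. 1 (1988).

[K99] J. Kollár, *An effective Łojasiewicz inequality for real polynomials*, Period. Math. Hungar. 38 (1999); arXiv:math/9904161.

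[KS] K. Kurdyka, S. Spodzieja, *Separation of real algebraic sets and the Łojasiewicz exponent*, Proc. Amer. Math. Soc. 142 (2014).

[LT] M. Lejeune-Jalabert, B. Teissier, *Clôture intégrale des idéaux et équisingularité*, Ann. Fac. Sci. Toulouse Math. 17 (2008).

[LMP] G. Li, B. S. Mordukhovich, T.-S. Phạm, *New fractional error bounds for polynomial systems with applications to Hölderian stability in optimization and spectral theory of tensors*, Math. Program. 153 (2015).

[LPR] Z.-Q. Luo, J.-S. Pang, D. Ralph, *Mathematical Programs with Equilibrium Constraints*, Cambridge University Press, 1996.

[NPH] H.-D. Nguyen, T.-S. Phạm, P.-D. Hoang, *Topological invariants of plane curve singularities: polar quotients and Łojasiewicz gradient exponents*, Internat. J. Math. 30 (2019); arXiv:1708.08295.

[W] J. Warga, *A necessary and sufficient condition for a constrained minimum*, SIAM J. Optim. 2 (1992).
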